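# Polynomially hyponormal operators are subnormal, and the sharp degree in the lifting problem for commuting subnormals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a bounded Hilbert space operator $T$ is subnormal if $p(T)$ is hyponormal for every polynomial $p$. This contradicts the non-constructive existence theorem of Curto and Putinar, which has been the accepted answer to this question since 1991. The same implication holds for commuting tuples. We also prove that a commuting $d$-tuple has a commuting normal extension if and only if every product $(T_1-a_1)\cdots(T_d-a_d)$ is subnormal, and that the degree $d$ cannot be lowered. For pairs, this replaces Franks' degree $5$ by the optimal degree $2$. Finally, we extend a theorem of Curto, Lee and Yoon on powers of certain weighted shifts to all commuting tuples of subnormal operators.

## 1. Introduction

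All operators are bounded and act on a complex Hilbert space $H$. An operator $A$ is *hyponormal* if $\|A^*y\|\le\|Ay\|$ for all $y$. It is *paranormal* if $\|Ay\|^2\le\|A^2y\|\,\|y\|$ for all $y$. A commuting tuple $T=(T_1,\dots,T_d)$ is *subnormal* if it is the restriction of a tuple of commuting normal operators to a common invariant subspace. Subnormal operators are hyponormal, and hyponormal operators are paranormal.

If $T$ is subnormal, so is $p(T)$ for every polynomial $p$. Two classical problems ask for converses.

**Polynomial hyponormality.** If $p(T)$ is hyponormal for every $p\in\mathbb C[z]$, must the operator $T$ be subnormal? McCullough and Paulsen [MP] reduced this question to weighted shifts. Curto and Putinar [CP1, CP2] published a negative answer, obtained by separating convex cones. Finding an explicit example has remained an open problem; see, for instance, [KK].

**The Lifting Problem for Commuting Subnormals.** When do commuting subnormal operators have commuting normal extensions? Abrahamse [Ab] and Lubin [Lu1] showed that they need not, and Curto and Yoon [CY] showed that joint hyponormality is not enough. Lubin [Lu2] asked whether it suffices that every $p(T_1,T_2)$, or merely $T_1+T_2$, be subnormal. Franks [Fr] answered the first question affirmatively, and showed that for pairs the polynomials of degree at most $5$ suffice. Lee, Lee and Yoon [LLY1] answered the second negatively.

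Curto, Lee and Yoon [CLY] studied the problem through powers. For 2-variable weighted shifts with subnormal components and a core of tensor form, they proved that subnormality of one power $(T_1^m,T_2^n)$ implies subnormality of $(T_1,T_2)$. This was extended to shifts with a subnormal corner in [LLY2].

We prove the following.

**Theorem A.** *Let $T=(T_1,\dots,T_d)$ be a commuting tuple, $d\ge1$. The following are equivalent.*

- (a) *$T$ is subnormal.*
- (b) *$p(T)$ is hyponormal for every polynomial $p$.*
- (c) *$p(T)$ is paranormal for every polynomial $p$.*
- (d) *$|\langle p(T)^2y,y\rangle|\le\|p(T)y\|^2$ for every polynomial $p$ and every $y\in H$.*

*In particular, every polynomially hyponormal operator is subnormal.*

**Theorem A is incompatible with the main theorem of [CP1, CP2].** For this reason the proof for one operator is given first, in Sections 2 and 3. It is short and uses only classical facts. Section 7 discusses the conflict.

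No bound on the degree is possible in (b), since for every $k$ there are $k$-hyponormal weighted shifts that are not subnormal [Cu]. If the operators $p(T)$ are assumed subnormal, we can determine the required degree exactly.

**Theorem B.** *Let $d\ge2$.*

- (i) *A commuting $d$-tuple $T$ is subnormal if and only if $(T_1-a_1)\cdots(T_d-a_d)$ is subnormal for every $a\in\mathbb C^d$.*
- (ii) *There is an explicit commuting $d$-variable weighted shift $T$ that is not subnormal, although $p(T)$ is subnormal whenever $\deg p\le d-1$.*
- (iii) *For any finite set of polynomials $p_1,\dots,p_r$, there is a commuting $d$-tuple $T$ that is not subnormal, although every $p_j(T)$ is subnormal.*

Thus a commuting pair has a commuting normal extension exactly when $T_1T_2+aT_1+bT_2$ is subnormal for all $a,b\in\mathbb C$. Part (iii) contains the negative answer of [LLY1].

**Theorem C.** *Let $T_1,\dots,T_d$ be commuting subnormal operators. If $(T_1^{n_1},\dots,T_d^{n_d})$ is subnormal for some $n_1,\dots,n_d\ge1$, then $(T_1,\dots,T_d)$ is subnormal.*

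The proof of Theorem A has two steps. First, hyponormality of the operators $e^{\lambda T}$ forces the numbers $\langle T^jx,T^kx\rangle$ to be the moments of a compactly supported distribution. Second, this distribution is nonnegative on every function $|h|^2(\operatorname{Im}f)^2$ with $f,h$ entire, and there is an approximate identity consisting of such functions. So the distribution is a positive measure.

### Conventions

Inner products are linear in the first variable, $dm$ denotes Lebesgue measure, and $\lambda\cdot T=\sum_j\lambda_jT_j$. We use the following criterion of Embry, Lambert and Lubin [Em, La, Lu1]. It is recorded in this form in [ASS, (2.1)].

**Criterion.** *A commuting tuple $T$ is subnormal if and only if*
$$\sum_{\alpha,\beta\in\mathbb Z_+^d}c_\alpha\overline{c_\beta}\,\|T^{\alpha+\beta}x\|^2\ge0\tag{1}$$
*for every $x\in H$ and every finitely supported family of scalars $(c_\alpha)$.*

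It suffices to check (1) for a dense set of vectors $x$. The criterion shows that norm limits of subnormal operators are subnormal. Also, (1) holds for a given $x$ if $\|T^\alpha x\|^2=\int|z^\alpha|^2d\mu$ for all $\alpha$, where $\mu$ is a positive measure.

## 2. Two lemmas

A compactly supported distribution on $\mathbb C^d=\mathbb R^{2d}$ is a continuous linear functional on $C^\infty(\mathbb C^d)$. Convergence in $C^\infty$ means locally uniform convergence of all derivatives.

**Lemma 1.** *Let $T$ be a commuting $d$-tuple and $x\in H$. Suppose that*
$$|\langle e^{\lambda\cdot T}x,e^{-\lambda\cdot T}x\rangle|\le\|x\|^2\qquad(\lambda\in\mathbb C^d).\tag{2}$$
*Then there is a compactly supported distribution $D_x$ on $\mathbb C^d$ such that*
$$D_x(f\bar g)=\langle f(T)x,g(T)x\rangle\qquad\text{for all entire }f,g.\tag{3}$$

*Proof.* For $\lambda,\mu\in\mathbb C^d$ put
$$G(\lambda,\mu)=\langle e^{\mu\cdot T^*}e^{\lambda\cdot T}x,x\rangle=\sum_{\alpha,\beta}\frac{\lambda^\alpha\mu^\beta}{\alpha!\,\beta!}\langle T^\alpha x,T^\beta x\rangle .$$
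Introduce coordinates $\zeta=(\xi,\eta)\in\mathbb C^{2d}$ by
$$\lambda=\tfrac12(-i\xi-\eta),\qquad\mu=\tfrac12(-i\xi+\eta),$$
and set $F(\zeta)=G(\lambda,\mu)$. For $z=s+it$ with $s,t\in\mathbb R^d$, we have
$$\lambda\cdot z+\mu\cdot\bar z=-i(\xi\cdot s+\eta\cdot t).$$

The function $F$ is entire, and $|F(\zeta)|\le\|x\|^2e^{R|\zeta|}$ for some $R$, because the $T_j$ are bounded. If $\zeta$ is real, then $\mu=-\bar\lambda$, so $|F(\zeta)|\le\|x\|^2$ by (2).

For fixed $\zeta$, the function $w\mapsto F(\operatorname{Re}\zeta+w\operatorname{Im}\zeta)$ has exponential type at most $R|\operatorname{Im}\zeta|$ and is bounded by $\|x\|^2$ on the real axis. The Phragmén–Lindelöf theorem, applied at $w=i$, gives
$$|F(\zeta)|\le\|x\|^2e^{R|\operatorname{Im}\zeta|}.$$
By the Paley–Wiener–Schwartz theorem [Hö, Theorem 7.3.1], an entire function with this bound is the Fourier–Laplace transform of a compactly supported distribution $D_x$. That is,
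$$D_x(e^{\lambda\cdot z+\mu\cdot\bar z})=G(\lambda,\mu)\qquad(\lambda,\mu\in\mathbb C^d).$$
Comparing Taylor coefficients gives (3) for monomials, hence for polynomials. The Taylor polynomials $f_n$ of an entire function $f$ converge to $f$ in $C^\infty$, and $f_n(T)\to f(T)$ in norm. This gives (3) in general. ∎

**Lemma 2.** *There are entire functions $f_0,h_0$ on $\mathbb C$ such that $k=|h_0|^2(\operatorname{Im}f_0)^2$ satisfies $\int_{\mathbb C}k\,dm=1$.*

*Proof.* Put
$$E(w)=\int_0^we^{-v^2}dv,\qquad U(w)=e^{w^2}\operatorname{Im}E(w).$$
Let $w=s+it$. Since $E(s)$ is real, integration along the vertical segment from $s$ to $w$ gives
$$\operatorname{Im}E(w)=e^{-s^2}\int_0^te^{r^2}\cos(2sr)\,dr .$$
As $|e^{w^2}|=e^{s^2-t^2}$, it follows that
$$|U(w)|=\left|\int_0^{|t|}e^{r^2-t^2}\cos(2sr)\,dr\right|.\tag{4}$$

We estimate (4) in two ways, and may assume $t>0$. On $[0,t]$ we have $r^2-t^2\le t(r-t)$, so $|U(w)|\le1/t$. For $s\ne0$, integration by parts shows that the integral in (4) equals
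$$\frac{\sin(2st)}{2s}-\frac1{2s}\int_0^t2re^{r^2-t^2}\sin(2sr)\,dr .$$
Since $\int_0^t2re^{r^2-t^2}dr\le1$, this gives $|U(w)|\le1/|s|$. Together, the two bounds give $|U(w)|^2\le2/|w|^2$.

Hence the continuous function
$$|U(z^2)|^2=|e^{z^4}|^2\big(\operatorname{Im}E(z^2)\big)^2$$
is at most $2/|z|^4$, and so is integrable on $\mathbb C$. It is not identically zero, since $U(i)\ne0$ by (4). Take $f_0(z)=E(z^2)$ and $h_0(z)=ce^{z^4}$, with a normalizing constant $c>0$. ∎

The function $U$ is a decaying solution of $\bar\partial U=\frac i2e^{w^2-\bar w^2}$. Its choice was suggested by Bukhgeim's use of this quadratic phase in inverse problems [Bu].

## 3. Proof of Theorem A for one operator

We begin with the easy implications, which hold for every $d$. Clearly (a)⇒(b)⇒(c). The implication (b)⇒(d) is also immediate: for hyponormal $A$,
$$|\langle A^2y,y\rangle|=|\langle Ay,A^*y\rangle|\le\|Ay\|^2.\tag{5}$$

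For (c)⇒(d), let $A=p(T)$ and $\|y\|=1$. For real $t$, paranormality of $I+tA$ gives
$$\begin{aligned}0&\le\|(I+tA)^2y\|^2-\|(I+tA)y\|^4\\&=2t^2\Big(\|Ay\|^2+\operatorname{Re}\langle A^2y,y\rangle-2(\operatorname{Re}\langle Ay,y\rangle)^2\Big)+O(t^3).\end{aligned}$$
Thus $-\operatorname{Re}\langle A^2y,y\rangle\le\|Ay\|^2$. Replacing $p$ by $e^{i\theta}p$ gives (d).

**Proof of (d)⇒(a) for one operator.** By norm approximation, (d) gives
$$|\langle f(T)^2y,y\rangle|\le\|f(T)y\|^2\qquad(f\text{ entire},\ y\in H).\tag{6}$$
Fix $x\in H$.

*Step 1.* Take $f(z)=e^{\lambda z}$ and $y=e^{-\lambda T}x$ in (6). The result is exactly (2). Let $D_x$ be the distribution from Lemma 1.

*Step 2.* For entire $f,h$ we have
$$4|h|^2(\operatorname{Im}f)^2=2\,(fh)\overline{(fh)}-(f^2h)\bar h-h\overline{(f^2h)} .$$
Put $y=h(T)x$. By (3) and (6),
$$D_x\big(|h|^2(\operatorname{Im}f)^2\big)=\tfrac12\Big(\|f(T)y\|^2-\operatorname{Re}\langle f(T)^2y,y\rangle\Big)\ge0.\tag{7}$$

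*Step 3.* Let $k$ be as in Lemma 2, and put $k_\varepsilon(z)=\varepsilon^{-2}k(z/\varepsilon)$. Every translate $k_\varepsilon(\cdot-a)$ has the form $|h|^2(\operatorname{Im}f)^2$ with $f,h$ entire. Let $\phi\in C_c^\infty(\mathbb C)$ be nonnegative. The Riemann sums of
$$(\phi*k_\varepsilon)(z)=\int\phi(a)k_\varepsilon(z-a)\,dm(a)$$
converge in $C^\infty$, because $k_\varepsilon$ is smooth and $\phi$ has compact support. So (7) gives $D_x(\phi*k_\varepsilon)\ge0$.

Since $k\ge0$ and $\int k\,dm=1$, every derivative $\partial^\gamma(\phi*k_\varepsilon)=(\partial^\gamma\phi)*k_\varepsilon$ converges uniformly to $\partial^\gamma\phi$ as $\varepsilon\to0$. Therefore $D_x(\phi)\ge0$.

A nonnegative distribution is a positive measure [Hö, Theorem 2.1.7]. So $D_x$ is a compactly supported positive measure $\mu_x$, and
$$\langle T^jx,T^lx\rangle=\int z^j\bar z^{\,l}\,d\mu_x\qquad(j,l\ge0).$$
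This holds for every $x$, so $T$ is subnormal by (1). ∎

**Example.** A much studied candidate for a counterexample is the shift $W$ with weights $\sqrt u,\sqrt{2/3},\sqrt{3/4},\dots$ (see [Cu, KK]). It is subnormal exactly when $u\le1/2$. For its first basis vector $e_0$, formula (3) holds by direct computation with
$$D_{e_0}=\tfrac{2u}{\pi}\,1_{\{|z|<1\}}\,dm+(1-2u)\delta_0 .$$
Choose $b$ with $k(b)>0$. Then $D_{e_0}(k(b+Nz))=(1-2u)k(b)+O(N^{-2})$. If $u>1/2$, this is negative for large $N$. By (5) and the identity in (7), the operator $E((b+NW)^2)$ is then not hyponormal. Neither are its Taylor polynomials of sufficiently high degree.

## 4. Tuples

**Proof of Theorem B(i).** Necessity is clear. For the converse, put $q_a(z)=\prod_j(z_j-a_j)$ and assume that every $q_a(T)$ is subnormal.

If all $\lambda_j\neq0$, then
$$\varepsilon^{-1}\Big(\prod_j(I+\varepsilon\lambda_jT_j)-I\Big)$$
is an affine function of some $q_a(T)$, so it is subnormal. It tends to $\lambda\cdot T$ as $\varepsilon\to0$. By norm closure, $\lambda\cdot T$ is subnormal for every $\lambda\in\mathbb C^d$. Hence $e^{\lambda\cdot T}$ is hyponormal, and (5) gives (2). Fix $x$ and let $D_x$ be as in Lemma 1.

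Put $\kappa_N(z)=\exp(-N|z_1\cdots z_d|^2)$. Let $\nu_a$ be the scalar spectral measure at $x$ of a normal extension of $q_a(T)$. The exponential series converges in $C^\infty$, so
$$D_x(\kappa_N(\cdot-a))=\sum_{n\ge0}\frac{(-N)^n}{n!}\|q_a(T)^nx\|^2=\int e^{-N|w|^2}d\nu_a(w)\ge0.\tag{8}$$

Let $P=\{z:\max_j|z_j|<R\}$ and $c_N=\int_P\kappa_N\,dm$. We claim that, for each fixed $R$, the probability measures $c_N^{-1}1_P\kappa_N\,dm$ concentrate at $0$ as $N\to\infty$. For $l\ge1$, as $M\to\infty$,
$$J_l(M):=\int_{[0,1]^l}e^{-Mu_1\cdots u_l}du=\int_0^1e^{-Mv}\frac{(\log(1/v))^{l-1}}{(l-1)!}\,dv\sim\frac{(\log M)^{l-1}}{(l-1)!\,M}.$$
Substitute $u_j=|z_j|^2/R^2$ and $M=NR^{2d}$. For $0<\delta<1$, the set $\{u_j\ge\delta\}$ has probability at most $J_{d-1}(\delta M)/J_d(M)$. This tends to $0$, which proves the claim.

Now let $\phi\in C_c^\infty(\mathbb C^d)$ be nonnegative, and let $\Omega$ be a bounded open neighborhood of the support of $D_x$. Choose $R$ so that $\Omega-\operatorname{supp}\phi\subset P$. On $\Omega$ we have
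$$c_N^{-1}\,\phi*\kappa_N=\phi*(c_N^{-1}1_P\kappa_N).$$
By the claim, the right side converges to $\phi$ uniformly with all derivatives. By (8), $D_x(\phi*\kappa_N)\ge0$. Hence $D_x(\phi)\ge0$.

So $D_x$ is a positive measure for every $x$, and $T$ is subnormal by (1). ∎

**End of the proof of Theorem A.** Suppose a tuple $T$ satisfies (d). Then each single operator $q_a(T)$ satisfies (d), so it is subnormal by Section 3. By Theorem B(i), $T$ is subnormal. ∎

## 5. Sharpness

Both examples come from a density that changes sign. Let $\rho$ be a bounded, compactly supported, real function on $\mathbb C^d$ that is negative on some ball. Suppose that
$$\langle g,h\rangle=\int g\bar h\,\rho\,dm$$
is an inner product on $\mathbb C[z_1,\dots,z_d]$ for which multiplication by each $z_j$ is bounded. Let $T$ be the tuple of these multiplications on the completion.

The tuple $T$ is not subnormal. Otherwise the scalar spectral measure at the vector $1$ would be a compactly supported positive measure with the same moments as $\rho\,dm$. By the Stone–Weierstrass theorem the two measures would be equal, which is impossible.

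On the other hand, $p(T)$ is subnormal provided that
$$\int|h|^2\,\psi(p)\,\rho\,dm\ge0\quad\text{for all polynomials }h\text{ and all continuous }\psi\ge0\text{ on }\mathbb C.\tag{9}$$
Indeed, the choice $\psi(w)=\big|\sum_jc_j|w|^{2j}\big|^2$ gives (1) for the operator $p(T)$ and the vector $h$.

### Proof of Theorem B(ii)

Take
$$\rho=10\cdot1_{\{1<|z|<2\}}-1_{\{|z|\le1\}}.$$
The monomials are orthogonal, and
$$\gamma_\alpha:=\int|z^\alpha|^2\rho\,dm=\frac{\pi^d\,\alpha!}{(|\alpha|+d)!}\big(10\cdot4^{|\alpha|+d}-11\big)>0 .$$
So $T$ is the commuting weighted shift with weights $(\gamma_{\alpha+e_j}/\gamma_\alpha)^{1/2}\le\sqrt5$. It is not subnormal. We must show that $p(T)$ is subnormal when $\deg p\le d-1$.

By norm closure it suffices to treat a dense set of such $p$. So assume that $p$ has degree exactly $d-1$, and that the gradient of its leading homogeneous part does not vanish on $\mathbb C^d\setminus\{0\}$.

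Put $n=d-1$. For a regular value $c$ of $p$, the fiber $Y=\{p=c\}$ is a Stein manifold of dimension $n\ge1$. Its closure $X\subset\mathbb P^d$ is a smooth hypersurface of degree $d-1$ that meets the hyperplane at infinity transversally.

For an $(n,0)$-form $\eta=g\,dw_1\wedge\dots\wedge dw_n$ on $Y$, let $|\eta|^2$ denote the measure $|g|^2dm(w)$. It does not depend on the local coordinates. Let $\omega_c$ be the holomorphic $n$-form on $Y$ determined by $dp\wedge\omega_c=dz_1\wedge\dots\wedge dz_d$. Sard's theorem and Fubini's theorem in local coordinates $(p,w)$ give
$$\int|h|^2\psi(p)\rho\,dm=\int_{\mathbb C}\psi(c)\Big(\int_{\{p=c\}}\rho\,|h\omega_c|^2\Big)dm(c).$$
Thus (9) follows once we prove that, for every holomorphic $n$-form $\eta$ on $Y$,
$$\int_{Y\cap\{|z|\le1\}}|\eta|^2\le10\int_{Y\cap\{1<|z|<2\}}|\eta|^2.\tag{10}$$

We use the following case of the Hörmander–Demailly estimate for $(n,1)$-forms [De, Théorème 4.1].

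> Let $Y$ be a Stein manifold of dimension $n$ and $\varphi$ a smooth strictly plurisubharmonic function on $Y$. Let $\chi\in C_c^\infty(Y)$ be real and let $\eta$ be a holomorphic $n$-form. Then there is an $(n,0)$-form $v$ with $\bar\partial v=\bar\partial(\chi\eta)$ and
> $$\int_Ye^{-\varphi}|v|^2\le\int_Y|\partial\chi|_\varphi^2\,e^{-\varphi}|\eta|^2 .$$
> Here $|\partial\chi|^2_\varphi$ is the supremum of $|\partial\chi(\xi)|^2/\sum\varphi_{j\bar l}\,\xi_j\bar\xi_l$ over nonzero holomorphic tangent vectors $\xi$.

Take $\varphi=\log(1+|z|^2)$. Take a smooth real $\chi$ on $\mathbb C^d$ that equals $1$ on $\{|z|\le1\}$, is supported in $\{|z|<2\}$, and satisfies $|\nabla\chi|\le2$. Restrict both functions to $Y$. We have
$$\sum\varphi_{j\bar l}\,\xi_j\bar\xi_l\ge\frac{|\xi|^2}{(1+|z|^2)^2},\qquad|\partial\chi(\xi)|\le\tfrac12|\nabla\chi||\xi|\le|\xi|.$$
Hence $|\partial\chi|_\varphi^2e^{-\varphi}\le1+|z|^2\le5$ on the shell $\{1<|z|<2\}$, and it vanishes elsewhere. So
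$$\int_Y\frac{|v|^2}{1+|z|^2}\le5\int_{Y\cap\{1<|z|<2\}}|\eta|^2.\tag{11}$$

The form $\sigma=\chi\eta-v$ is holomorphic on $Y$, and $\int_Y(1+|z|^2)^{-1}|\sigma|^2<\infty$. Near a point of $X\setminus Y$, transversality gives a local coordinate $t$ on $X$ such that $X\setminus Y=\{t=0\}$ and $(1+|z|^2)^{-1}$ is comparable to $|t|^2$. Then $t\sigma$ is locally square integrable, so it extends holomorphically across $\{t=0\}$.

Therefore $\sigma$ defines a holomorphic section of $K_X\otimes\mathcal O_X(1)$. By the adjunction formula,
$$K_X\otimes\mathcal O_X(1)\cong\mathcal O_X\big((d-1)-(d+1)+1\big)=\mathcal O_X(-1).$$
This bundle has no nonzero holomorphic sections, since $X$ is compact and of pure dimension $n\ge1$. Hence $v=\chi\eta$. On $\{|z|\le1\}$ we have $\chi=1$ and $(1+|z|^2)^{-1}\ge1/2$, so (11) gives (10). ∎

### Proof of Theorem B(iii)

We may discard constant polynomials and assume $r\ge1$. Choose a point $a$ at which every $dp_j$ is nonzero. Let $\Delta\subset\mathbb C$ be the disc of radius $\varepsilon$, and let $B_s\subset\mathbb C^{d-1}$ be the ball of radius $s$, both centered at $0$.

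For small $\varepsilon$ there are bounded neighborhoods $U_j$ of $a$ and biholomorphic maps $\Phi_j:U_j\to\Delta\times B_{2\varepsilon}$, with $\Phi_j(a)=0$ and with first coordinate $p_j-p_j(a)$. Choose a ball $B$ about $a$ contained in every $\Phi_j^{-1}(\Delta\times B_\varepsilon)$, and a ball $\Omega$ containing every $U_j$.

Orthogonality of monomials shows that, for $g$ holomorphic on $B_{2\varepsilon}$,
$$\int_{B_\varepsilon}|g|^2dm\le\frac13\int_{B_{2\varepsilon}\setminus B_\varepsilon}|g|^2dm.$$
Apply this on each slice $\{c\}\times B_{2\varepsilon}$ to the function $(h\circ\Phi_j^{-1})\det(\Phi_j^{-1})'$. Since $\psi(p_j)$ is constant on slices, integration over $c$ gives
$$\int_B|h|^2\psi(p_j)\,dm\le\frac13\int_{\Omega\setminus B}|h|^2\psi(p_j)\,dm .$$
So $\rho=1_{\Omega\setminus B}-1_B$ satisfies (9) for every $p_j$. Taking $\psi=1$ also gives
$$\tfrac12\int_\Omega|h|^2dm\le\int|h|^2\rho\,dm\le\int_\Omega|h|^2dm.$$
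Thus $\rho$ defines an inner product for which the coordinate multiplications are bounded. The resulting tuple has the required properties. ∎

## 6. Powers

**Proof of Theorem C.** Fix $x\in H$. Take the scalar spectral measure at $x$ of a commuting normal extension of $(T_1^{n_1},\dots,T_d^{n_d})$, and push it forward by $w\mapsto(|w_1|^{2/n_1},\dots,|w_d|^{2/n_d})$. This gives a compactly supported positive measure $\mu$ on $[0,\infty)^d$ such that
$$\|T^\alpha x\|^2=\int t^\alpha\,d\mu(t)\tag{12}$$
whenever $n_i$ divides $\alpha_i$ for all $i$. We remove the divisibility conditions one at a time.

Suppose (12) holds whenever $n_i$ divides $\alpha_i$ for all $i\ge j$. Fix $\beta$ with $\beta_j=0$ such that $n_i$ divides $\beta_i$ for all $i>j$. Since $T_j$ is subnormal, there is a compactly supported positive measure $\nu$ on $[0,\infty)$ with
$$\|T_j^lT^\beta x\|^2=\int s^l\,d\nu(s)\qquad(l\ge0).$$
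Let $\nu'$ be the image of $t^\beta d\mu(t)$ under $t\mapsto t_j$. By the inductive hypothesis, $\nu$ and $\nu'$ agree on all polynomials in $s^{n_j}$. These are dense in $C[0,R]$ for every $R$, so $\nu=\nu'$. Hence (12) holds for $\alpha=\beta+le_j$ and all $l\ge0$.

After $d$ steps, (12) holds for all $\alpha$. This implies (1), so $T$ is subnormal. ∎

## 7. The cone of Curto and Putinar

Let $\mathcal W$ be the convex cone of finite sums of polynomials of the forms
$$(1-|z|^2)|p|^2\qquad\text{and}\qquad|p+\bar qr|^2\qquad(p,q,r\in\mathbb C[z]).$$
Under Agler's correspondence [Ag], as used in [MP, CP1, CP2], linear functionals that are nonnegative on $\mathcal W$ describe cyclic polynomially hyponormal contractions. Theorem A has the following dual form.

**Corollary 3.** *Every real-valued polynomial $P(z,\bar z)$ that is strictly positive on the closed unit disc belongs to $\mathcal W$.*

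*Proof.* We have $1-|z|^{2j}\in\mathcal W$ for all $j$. For $|c|=1$,
$$2+2\operatorname{Re}(cz^j\bar z^{\,l})=|cz^j+z^l|^2+(1-|z|^{2j})+(1-|z|^{2l})\in\mathcal W.$$
So $1$ is an algebraic interior point of $\mathcal W$ in the space of real-valued polynomials. Suppose $P\notin\mathcal W$. The Hahn–Banach theorem gives a linear functional $L$ with $L\ge0$ on $\mathcal W$, $L(1)=1$ and $L(P)\le0$. Extend $L$ complex linearly.

The form $\langle p,r\rangle=L(p\bar r)$ is positive semidefinite on $\mathbb C[z]$. Multiplication by $z$ induces a contraction $T$ on the associated Hilbert space. Moreover,
$$0\le L(|p+\bar qr|^2)=\|p+q(T)^*r\|^2+\|q(T)r\|^2-\|q(T)^*r\|^2 .$$
Letting $p$ tend to $-q(T)^*r$ shows that $q(T)$ is hyponormal. By Theorem A, $T$ is a subnormal contraction. So $L$ is integration against a probability measure on the closed disc, and $L(P)>0$. This is a contradiction. ∎

Strict positivity is needed here, and this shows how a separation argument can fail.

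**Proposition 4.** *Define a linear functional $\Lambda$ on homogeneous quartics in $z,\bar z$ by*
$$\Lambda(|z|^4)=\Lambda(z^3\bar z)=\Lambda(z\bar z^3)=1,\qquad\Lambda(z^4)=\Lambda(\bar z^4)=0 .$$
*Then $\Lambda$ is nonnegative on every homogeneous quartic in $\mathcal W$, and $\Lambda((\operatorname{Im}z)^4)<0$. In particular, $(\operatorname{Im}z)^4\notin\mathcal W$. However, no linear extension of $\Lambda$ to all polynomials is nonnegative on $\mathcal W$.*

*Proof.* Let $Q\in\mathcal W$ be a homogeneous quartic. Each summand of $Q$ is nonnegative on the disc, so each is $O(|z|^4)$ at the origin. Comparing terms of degree four writes $Q$ as a sum of terms $|u|^2$, where $u$ is the quadratic part of a polynomial $p+\bar qr$ with no constant or linear terms.

By absorbing $\overline{q(0)}\,r$ into $p$, we may assume $q(0)=0$. The coefficient of $\bar z$ then gives $q'(0)=0$ or $r(0)=0$. So $u=az^2+b\bar z^2$ or $u=az^2+b|z|^2$. In these cases $\Lambda(|u|^2)$ equals $|a|^2+|b|^2$ and $|a+b|^2$ respectively. Hence $\Lambda(Q)\ge0$.

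Next, $16\,\Lambda((\operatorname{Im}z)^4)=\Lambda((z-\bar z)^4)=-2$.

Finally, Corollary 3 gives $(\operatorname{Im}z)^4+\varepsilon\in\mathcal W$ for every $\varepsilon>0$. So any functional that is nonnegative on $\mathcal W$ is nonnegative at $(\operatorname{Im}z)^4$, and cannot extend $\Lambda$. ∎

Thus $\mathcal W$ does omit some squares, and a functional on homogeneous quartics can detect this. But $\mathcal W$ is not closed, and such a functional yields no operator. The usual extension theorem for positive functionals does not apply, because every homogeneous quartic vanishes at $0$ and so is not an interior point of $\mathcal W$.

As I recall it, the construction in [CP1, CP2] starts from a functional on homogeneous quartics and then extends it. Proposition 4 suggests that this extension is the step that fails. I have not checked those papers line by line, so I offer this only as the likely location of the error. None of the proofs above depends on it.
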